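# Two-query PCPs of size O(n log n) with arbitrarily small error

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0 we reduce satisfiability of circuits of size n to label cover of size O(n log n), with constant alphabet, perfect completeness and soundness error ε. Two-query PCPs with small error were previously known at size n(log n)^C, and size O(n log n) was known only with more queries or with error close to 1. The proof also gives codes of constant rate with a constant-query test that measures the agreement of any word with the code to within ε.

## 1. Introduction

Kaufman and Oppenheim [KO2] showed that high-dimensional expansion implies a strengthened form of local testability. The larger goal of this line of work is to obtain codes and proofs that have little redundancy and very sound tests at the same time. Locally testable codes of constant rate are now known [DELLM, PK], including ones that support multiplication [GJ, Li]. For proofs, the shortest known length and the strongest soundness have come from different constructions.

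A *label cover* instance is a bipartite multigraph with a left alphabet, a right alphabet, and on each edge a map from the left alphabet to the right one. Its *value* is the largest fraction of edges respected by a labelling. It is the standard form of a two-query PCP. For circuits of size n, the best previous results are as follows.

| Source | Size | Queries | Error |
|---|---|---|---|
| Moshkovitz–Raz [MR] | $n^{1+o(1)}$ | 2 | any ε |
| Bafna–Minzer–Vyas–Yun [BMVY] | $n(\log n)^{C(\varepsilon)}$ | 2 | any ε |
| Dikstein–Oppenheim–Valentiner-Branth [DOV] | $n(\log n)^{\exp(\mathrm{poly}(1/\varepsilon))}$ | 2 | any ε |
| Dikstein–Dinur–Hopkins–Singer (as reported in [GJ]) | $n(\log n)^{C}$ | 2 | any ε |
| Gay–Jeronimo [GJ] | $O(n\log n)$ | $O(1)$ | 1/2 |

Converting the last PCP to two queries gives error close to 1, and parallel repetition then raises its size to a power. We obtain both properties together.

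**Theorem A.** For every ε > 0 there is a deterministic polynomial-time reduction from Boolean circuits with n gates and wires to label cover instances with $O_\varepsilon(n\log n)$ vertices and edges, and with degrees and alphabets of size $O_\varepsilon(1)$. The value is 1 if the circuit is satisfiable and at most ε otherwise.

The size is linear in the number of bits in the usual description of the circuit. Håstad's reductions [Hås] have constant overhead on such instances, so we get the following.

**Corollary.** For every ε > 0, Circuit-SAT has a PCP of $O_\varepsilon(n\log n)$ bits that reads three bits, with completeness 1−ε and soundness 1/2+ε. It also reduces to distinguishing value 1−ε from value 7/8+ε for Max-3SAT with $O_\varepsilon(n\log n)$ clauses.

Write agr(f, C) for the largest fraction of coordinates on which f agrees with a word of C.

**Theorem B.** For every ε > 0 there are a finite field $\mathbb F$ and an infinite family of linear codes $C\subseteq\mathbb F^N$ of rate $\Omega_\varepsilon(1)$ and relative distance at least 1−ε. Each code has O(N) views V, which are multisets of $O_\varepsilon(1)$ coordinates, such that every word f satisfies
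$$\operatorname{agr}(f,C)\le \mathbb E_V\operatorname{agr}(f|_V,C|_V)\le \operatorname{agr}(f,C)+\varepsilon .$$

We do not obtain size O(n). The logarithm enters only in Lemma 3, which lays out the circuit on a fixed graph. Our dependence on ε is poor, and we claim no improvement in alphabet size or for subconstant ε.

### Method

We put Reed–Solomon codes on a Kaufman–Oppenheim coset complex [KO1], following Dinur, Liu and Zhang [DLZ]. There are two main new ingredients.

1. **Frobenius twists (Section 4).** Different directions use different Frobenius twists of the Reed–Solomon code. This gives constant rate, interpolation and division, with local distance 1−O(1/p) in characteristic p. The gap of the resulting PCP is independent of p.
2. **Powering with small error (Section 6).** Dinur's powering [Din] cannot in general push the error below 1/2 [Bog]. We show that it reaches any ε when the local distance is close to 1 and the complex has no small approximate covers. The dimension of the complex stays fixed.

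The role of covers in agreement tests was found in [DD2, BM]. We exclude them by the method of Kaufman, Oppenheim and Weinberger [KOW].

**Conventions.** Throughout, p is a sufficiently large prime and $q=p^5$. Constants in O(·) without a subscript are absolute. In particular, they do not depend on p.

## 2. The complex

Fix ℓ ≥ 2. Let $\mathfrak n$ be the algebra of 5×5 matrices over $\mathbb F_q[t]/(t^\ell)$ that are strictly upper triangular modulo t. Put
$$\tilde G=1+\mathfrak n,\qquad G=\{g\in\tilde G:\det g=1\},\qquad N=|G|=q^{10+24(\ell-1)}.$$

The set of *types* is $I=\mathbb Z/5$. Let $e_i=E_{i,i+1}$ for i = 1,…,4, and let $e_0=tE_{5,1}$. The nonzero products $e_{i,h}=e_ie_{i+1}\cdots e_{i+h-1}$ form a basis of $\mathfrak n$. Coordinates always refer to this basis, and h is the *height* of a coordinate.

Let $u_i(a)=1+ae_i$, $U_i=u_i(\mathbb F_q)$ and $\mathcal U=\bigcup_iU_i$. For $J\subsetneq I$, the groups $U_i$ with i ∈ J generate
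$$U_J=1+\operatorname{span}\{e_{i,h}: i,\dots,i+h-1\in J\}.$$
Thus $U_J\cap U_{J'}=U_{J\cap J'}$. Put $U_I=G$.

A coset $U_Jg$ is a *J-residue*. It is a *line* if |J| = 1 and a *patch* if |J| = 4. Each point lies in five patches, whose intersection is that point.

Let X be the simplicial complex whose vertices are the patches and whose faces are the sets of patches with a common point. Its top faces correspond to the points of G. Faces are weighted by choosing a uniform top face and then a uniform subface. The links of X are the analogous complexes of the groups $U_J$.

A *cochain* assigns to each oriented edge a permutation of {1,…,L}, with the inverse on the reversed edge. It *violates* a triangle if the product around that triangle is not the identity. It is a *cocycle* if it violates none. It is a *coboundary* if renumbering {1,…,L} at each vertex makes every edge the identity.

We use three published theorems. Let Γ be the group of matrices in $SL_5(\mathbb F_q[t])$ that are upper unitriangular modulo t.

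* **(F1)** (Tits; Abramenko–Mühlherr [AM].) For q ≥ 16, Γ is the amalgam of its subgroups $U_J$ with |J| ≤ 2. That is, they generate Γ and their multiplication tables present it. In particular, the $U_i$ generate G.
* **(F2)** (Bass–Milnor–Serre [BMS].) The kernel of Γ → G is generated by $SL_5(\mathbb F_q[t])$-conjugates of the matrices $1+aE_{ij}$ with i ≠ j and $t^\ell\mid a$. In particular, it is generated by elements of order p.
* **(F3)** (Dikstein–Dinur [DD1].) For every K there are $\lambda_0>0$ and K′ with the following property, for all L. Consider a pure 4-dimensional complex such that its graph, and the graphs of its links of positive dimension, have second largest eigenvalue at most $\lambda_0$. Suppose that in each vertex link, any cochain violating a δ fraction of triangles is Kδ-close to a coboundary. Then in the whole complex, any cochain violating a δ fraction of triangles is K′δ-close to a cocycle.

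**Lemma 1 (expansion).** Give a J-residue the uniform measure. Let $E_i$ denote averaging over lines of type i, and put $\lambda=2q^{-1/4}$.

(a) Every real function φ satisfies $(1-2q^{-1/2})\operatorname{Var}\varphi\le\sum_{i\in J}\|\varphi-E_i\varphi\|^2$.

(b) Let u ∈ J. If φ is constant on (J∖{u})-residues and ψ is constant on lines of type u, then $|\operatorname{Cov}(\varphi,\psi)|\le\lambda\sqrt{\operatorname{Var}\varphi\operatorname{Var}\psi}$.

(c) Suppose that on each line a function vanishes either identically or on at most a θ fraction. Then it vanishes either identically or on at most a 6θ fraction of the residue.

(d) Join two points of G if they share a line. Every set S with |S| ≤ 3N/4 has at least |S|/30 neighbours outside S.

*Proof.* Put $\Delta_i=1-E_i$ and $\Delta=\sum_{i\in J}\Delta_i$. For nonadjacent types these projections commute.

For adjacent types i, j, the incidence graph between the two families of lines in an {i,j}-residue is that of points and nonvertical lines in $\mathbb F_q^2$. Its second normalized singular value is $q^{-1/2}$. Decomposing the two projections into blocks of size at most two gives
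$$\Delta_i\Delta_j+\Delta_j\Delta_i\succeq-q^{-1/2}(\Delta_i+\Delta_j).$$
Hence $\Delta^2\succeq(1-2q^{-1/2})\Delta$. The kernel of Δ consists of the constants, which proves (a).

For (b), subtract the means. Part (a) gives $\|E_u\varphi\|^2\le2q^{-1/2}\|\varphi\|^2$, and $\langle\varphi,\psi\rangle=\langle E_u\varphi,\psi\rangle$.

For (c), apply (a) to the indicator of the support, of measure μ. Each term on the right is at most θμ, so μ = 0 or 1−μ ≤ 6θ.

For (d), apply (a) to the indicator of S. Each term on the right is at most the measure of the outer boundary of S. ∎

**Lemma 2 (no small approximate covers).** If L < p, every cochain on X that violates a δ fraction of triangles is O(δ)-close to a coboundary.

*Proof.* **Step 1: words in a vertex link.** A vertex link is the coset complex of the unitriangular group $U\subset SL_5(\mathbb F_q)$ with respect to $K_1,\dots,K_4$. Here $K_j$ is block diagonal with blocks {1,…,j} and {j+1,…,5}.

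We claim that a word of bounded length in $\bigcup K_j$ with product 1 can be erased by boundedly many uses of the multiplication tables of the $K_j$, uniformly in q.

Write $x_{ab}(\alpha)$ for the elementary matrices with (a,b) ≠ (1,5), and put $[g,h]=ghg^{-1}h^{-1}$. Two such letters lie in a common $K_j$ unless they are $x_{1i}$ and $x_{j5}$ with j ≤ i.

First take j < i. The letter $x_{13}$ commutes with $x_{25}$, because it commutes with $x_{24}$ and $x_{45}$. Likewise $x_{35}$ commutes with $x_{14}$, using $x_{12}$ and $x_{24}$. Then $x_{14}$ commutes with $x_{25}$, using $x_{23}$ and $x_{35}$.

Next put $w_i(\alpha,\beta)=[x_{1i}(\alpha),x_{i5}(\beta)]$. For 2 ≤ i < j ≤ 4, conjugate the relation $x_{i5}(\beta\gamma)=[x_{ij}(\beta),x_{j5}(\gamma)]$ by $x_{1i}(\alpha)$. The commutations just proved give
$$w_i(\alpha,\beta\gamma)=w_j(\alpha\beta,\gamma).$$
So $w_i(\alpha,\beta)$ depends only on αβ, and we call it $x_{15}(\alpha\beta)$. It commutes with each $x_{ab}$, as one sees by taking i ∉ {a,b}. It is therefore additive in its argument.

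We have derived each Steinberg relation in O(1) steps. These relations collect a word of bounded length into normal form in boundedly many steps, which proves the claim.

**Step 2: the link hypothesis of (F3).** Represent a letter $k\in K_j$, applied at h, by the path $K_1h,\ K_jh=K_jkh,\ K_1kh$. Each step above changes the path by backtracks and O(1) triangles. Every closed path of bounded length is within O(1) triangles of the path of a bounded word with product 1. So closed paths of bounded length can be filled with O(1) triangles. The link also has bounded diameter.

Fix a root and a path of bounded length from it to each vertex. Each edge e closes a loop, which is filled by a set Δ(e) of O(1) triangles. Given a cochain and h ∈ U, renumber the vertices by transport along the paths translated by h. The edge eh becomes the identity unless Δ(e)h contains a violated triangle. For uniform h, each translated triangle is uniform within its type. Averaging over h gives the link hypothesis with K = O(1).

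Lemma 1(b) gives the spectral hypothesis. By (F3), it remains to show that cocycles on X are coboundaries.

**Step 3: cocycles.** A cocycle defines a cover of X, with L sheets above each point of G. Each patch group acts on the sheets by transport through the corresponding vertex of X. These actions agree on intersections of the groups. By (F1), they extend to an action of Γ lying over its action on G.

The kernel of Γ → G preserves each fibre. It acts trivially by (F2), since L < p. Thus each orbit meets each fibre exactly once. Numbering the sheets by their orbits trivializes the cocycle. ∎

The next lemma is the standard embedding of minors in expanders. We follow the argument of Krivelevich and Nenadov [Kri].

**Lemma 3 (layout).** Given a circuit of size n, one can find in polynomial time a level ℓ with $N=O_p(n\log n)$, and relations $R_{g,T}\subseteq\{0,\dots,7\}^2$ for g ∈ G and $T\in\mathcal U$, with the following property. The circuit is satisfiable if and only if some $a:G\to\{0,\dots,7\}$ has $(a(g),a(Tg))\in R_{g,T}$ for all g and T.

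*Proof.* Convert the circuit to a 3-CNF. Use one vertex per clause and a path of copies for each variable. This gives a binary constraint system on eight symbols, with n′ = O(n) vertices and maximum degree 3. Take the least ℓ with N ≥ Cn′ log N, where C is a large absolute constant.

We find disjoint connected sets $B_v\subset G$, one for each vertex v, such that adjacent vertices get adjacent sets. We then impose equality within each $B_v$, put each original constraint on one connecting edge, and leave the other relations trivial.

Maintain a partition of G into discarded points A, the current sets $B_v$, and free points Z. Initially all points are free. While some vertex v is unplaced, perform the first applicable step.

1. If the set of a placed neighbour of v has no free neighbour, move that set to A and mark its vertex unplaced.
2. Choose a free neighbour of each of these at most three sets, or any free point if there are no such sets. Grow balls around the chosen points inside Z. If a ball S with |S| ≤ |Z|/2 has at most |S|/60 neighbours in Z∖S, move S to A.
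3. Otherwise, each ball exceeds |Z|/2 at radius O(log N), so the balls meet pairwise. Connect the chosen points using O(log N) free points, and let this set be $B_v$.

At all times, A has at most |A|/60 neighbours in Z, and the sets $B_v$ occupy at most N/240 points. By Lemma 1(d), |A| ≤ 3N/4 then implies |A| ≤ N/4. A step adds at most N/2 points to A, so |A| ≤ N/4 throughout and Z is never empty. Each step enlarges A or places a vertex, and a vertex is unplaced only when A grows. The process ends within n′+2N steps. ∎

## 3. The codes and their local testability

Let W be a finite-dimensional $\mathbb F_q$-space and let $c\in\mathbb Z/5$. A function $\mathbb F_q\to W$ has *c-degree at most D* if it is a polynomial of degree at most D in $a^{p^c}$.

A function f from a residue to W is a *codeword of degree D* if, on each line in that residue,
$$a\mapsto f(u_i(a)g)\quad\text{has } c\text{-degree at most } D\text{ for both } c=i-1\text{ and }c=i.$$
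Thus the adjacent types c and c+1 share the twist c. Degrees add under multiplication.

Unless another degree is specified, we take
$$D=5000p^4,\qquad \eta=6D/q=O(1/p).$$
By Lemma 1(c), distinct codewords on a residue agree on at most an η fraction of it.

Consider a {c,c+1}-residue. Apply the automorphism $a\mapsto a^{p^c}$ to its three coordinates, and call the results x, y, z. Put z′ = z−xy. On one family of lines, y varies and (x,z) is fixed. On the other, x varies and (y,z′) is fixed.

For a polynomial h, let $\deg_Yh$ be its degree in y in the coordinates (x,y,z). Let $\deg_Xh$ be its degree in x in the coordinates (x,y,z′). Put $|h|=\max(\deg_Xh,\deg_Yh)$.

**Lemma 4.**

(a) We have $\deg_zh\le2|h|$. The total degree of h is at most 5|h| in either coordinate system.

(b) Let q/p ≤ D′ < q/7. A function on $\mathbb F_q^3$ of degree at most D′ on all lines of both families is given by a polynomial h with |h| ≤ D′.

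*Proof.* (a) Give x, y, z the bidegrees (1,0), (0,1), (1,1). The change of coordinates preserves this grading, so we may assume h is bihomogeneous. Then $h=x^ay^bH(xy,z)$, where ab = 0, both a and b are at most |h|, and H is homogeneous of some degree k. If k > |h|, both $z^{k-|h|}$ and $(z-xy)^{k-|h|}$ divide H(xy,z). Hence k ≤ 2|h|, and both claims follow.

(b) Represent the function by a polynomial h(x,y,z) with individual degrees below q. Then $\deg_yh\le D'$.

First suppose $\deg_zh\le3D'$. Reduce h(x,y,z′+xy) modulo $x^q-x$. The result has degrees at most 4D′ in y and 3D′ in z′. By hypothesis, its degree in x is then at most D′. Substituting z′ = z−xy back gives individual degrees at most 7D′ < q, so it recovers h as a polynomial. Thus |h| ≤ D′, and $\deg_zh\le2D'$ by (a).

Now suppose $k=\deg_zh>3D'$. The space of functions in question is invariant under translations of z, and hence under Hasse derivatives in z. Decrease the base-p digits of k one unit at a time. Each step subtracts at most q/p ≤ D′, so we reach some k′ with 2D′ < k′ ≤ 3D′. By Lucas's theorem, the Hasse derivative of order k−k′ has z-degree exactly k′. This contradicts the previous paragraph. ∎

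For two nonadjacent types, choose one allowed twist for each. The residue becomes $\mathbb F_q^2$ with its axis-parallel lines. The analogue of Lemma 4 is then immediate, with |h| the larger individual degree.

**Proposition 5.** For every γ > 0 there are δ > 0 and $p_0$ such that the following holds for all $p\ge p_0$, all ℓ and all W. Let $(f_i)_{i\in J}$ be functions on a J-residue, where |J| ≥ 2 and $f_i$ satisfies the conditions on all lines of type i. If the $f_i$ all agree at a 1−δ fraction of points, then some codeword is γ-close to all of them.

*Proof.* **The case |J| = 2.** We adapt the argument of Polishchuk and Spielman [PS], as [DLZ] did over prime fields.

By counting coefficients, some nonzero scalar polynomial ω with individual degrees at most $\delta^{1/3}q$ vanishes wherever the two functions disagree. It is nonzero on at least a $1-3\delta^{1/3}\ge1/2$ fraction of points. Call a line *good* if ω does not vanish identically on it. At least half the lines of each family are good. For small δ and large p, we have D′ := D+|ω| < q/20.

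Treat each coordinate of W separately, using the same ω. The function $\omega f_i$ does not depend on i. By Lemma 4, it is a polynomial h with |h| ≤ D′. Write $h/\omega=h_1/\omega_1$ in lowest terms. On a good line of type i, the identity $h_1=\omega_1f_i$ holds between univariate polynomials.

Suppose $\rho=|\omega_1|>0$. By symmetry, assume $\rho=\deg_Y\omega_1$. The coefficients of $h_1$ in y have degree at most 5D′ < q/2. Those above $y^{\rho+D}$ vanish on all good lines, so they are zero.

Form the Sylvester matrix of $\omega_1$ and $h_1$ in y, with formal degrees ρ and ρ+D. Its determinant is a nonzero polynomial in the parameters of the line, of degree at most
$$5\rho(\rho+D)+5D'\rho\le10\rho D'.$$
At a good line, the ρ rows belonging to $h_1$ lie in the span of the other rows. So the determinant vanishes there to order at least ρ. The average order of vanishing of a nonzero polynomial over $\mathbb F_q$ is at most its degree divided by q [DKSS]. Hence ρ/2 ≤ 10ρD′/q, a contradiction.

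Thus f = h/ω is a polynomial of total degree at most 5D′, and it equals $f_i$ on the good lines of type i. Apply any linear check of a line code, in either twist, to f. The result is a polynomial of degree at most 5D′ in the parameters of the line. It vanishes on the good lines, and therefore on all lines. So f is a codeword. It equals both given functions wherever ω ≠ 0.

**The case |J| ≥ 3.** We use induction on |J|. For u ∈ J, call a (J∖{u})-residue a *u-cell*.

Decode each cell whose internal disagreement is at most $\sqrt\delta$, and put the zero codeword on the other cells. This gives functions $F_u$, each a codeword on every u-cell. Their distances from the $f_i$ are as small as we wish when δ is small.

Let $B_{uv}(g)$ indicate that $F_u$ and $F_v$ differ somewhere on the (J∖{u,v})-residue through g. In that case they differ on at least a 1−η fraction of it. So $b=\sum_{\{u,v\}}\mathbb E B_{uv}$ is initially as small as we wish. For a u-cell P, define
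$$s_u(P)=\sum_{v\ne u}\mathbb E_PB_{uv},\qquad o_u(P)=\sum_{\{v,w\}\not\ni u}\mathbb E_PB_{vw}.$$

Fix a small absolute constant γ′. By induction there is δ′ > 0 such that, if $o_u(P)<\delta'$, some codeword on P is close enough to all the $F_v$ with v ≠ u that using it for $F_u|_P$ makes $s_u(P)\le\gamma'/2$. To apply the induction hypothesis here, use for type i any $F_v$ with v ∉ {u,i}.

Make this replacement as long as some cell has $s_u(P)>\gamma'$ and $o_u(P)<\delta'$. Each replacement lowers b by at least γ′/2 times the measure of P. So the process stops, and the total measure changed is at most 2/γ′ times the initial b. At the end, since $s_u\le4$,
$$s_u^2\le\gamma's_u+(4/\delta')s_uo_u.\tag{1}$$

For distinct u, v, w, a point where $F_u\ne F_v$ has $F_w\ne F_u$ or $F_w\ne F_v$. Hence
$$(1-\eta)\mathbb E B_{uv}\le\mathbb E[B_{uv}B_{uw}]+\mathbb E[B_{uv}B_{vw}].$$
Lemma 1(b), applied inside a u-cell, gives $\mathbb E_P[B_{uv}B_{uw}]\le s_u(P)^2+\lambda s_u(P)$. Therefore
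$$b=O\Big(\sum_u\mathbb E s_u^2+\lambda b\Big).\tag{2}$$

If u ∉ {v,w}, then $B_{vw}$ is constant on lines of type u. Applying Lemma 1(b) in the whole residue gives $\mathbb E[s_uo_u]=O(b^2+\lambda b)$. Together with (1) and (2), this yields
$$b=O\big(\gamma'b+\lambda b+(b^2+\lambda b)/\delta'\big).$$
Choose γ′ small, which fixes δ′, and then choose p large. The inequality forces b to be zero or larger than an absolute constant. So b = 0 when δ is small. The $F_u$ then coincide and form the required codeword. ∎

**Corollary 6.** For every γ > 0 there is δ > 0 such that the following holds for large p. Suppose codewords $y_P$ are given on some patches. Suppose that for a 1−δ fraction of points g, all five patches through g are labelled and their labels agree at g. Then there is a codeword F on G such that, for a 1−γ fraction of points g, $F|_P=y_P$ on all five patches through g.

*Proof.* Fill the unlabelled patches with zero and apply Proposition 5 with J = I and a smaller γ. If $F|_P\ne y_P$, then they differ on at least a 1−η fraction of P. ∎

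## 4. Interpolation and division

A *class* is a subset of $\tilde G$ obtained by fixing the 20 coordinates of height at most 4. The $q^{20}$ classes are the cosets of a normal subgroup.

**Proposition 7.** There are spaces $S_0\subseteq S_1\subseteq\cdots$ of functions $\tilde G\to\mathbb F_q$, containing the constants, with the following properties.

(a) $S_kS_{k'}\subseteq S_{k+k'}$. Every member of $S_k$ restricts to a codeword of degree $2kp^4$ on G.

(b) Let H be a class and $T\in\mathcal U$. Every function on H extends to some $f\in S_{151}$ such that $g\mapsto f(T^{-1}g)$ also lies in $S_{151}$.

(c) For each class H there are $\nu_H\in S_{151}$, equal to 1 on H, and $x_{H,1},\dots,x_{H,15}\in S_1$, equal to 0 on H. Every $u\in S_k$ that vanishes on H satisfies
$$\nu_Hu=\sum_lx_{H,l}v_l\qquad\text{for some }v_l\in S_{k+151}.$$

For fixed p, the extensions in (b) and the functions $\nu_H$ and $x_{H,l}$ are computable in time polynomial in N.

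The proof uses a variety of Deligne–Lusztig type and an explicit form of the Cartier operator. No theory of either is needed.

*Proof.* **The ring.** Choose sets $J_c\subset I$ with $|J_c|\le3$, for $c\in\mathbb Z/5$. Let $b_c$ be a generic element of $U_{J_c}$ and $Z_c$ a generic element of $1+\mathfrak n$, so that their coordinates are indeterminates. List the coordinates of all the $b_c$ as $\mathsf b_1,\dots,\mathsf b_d$, where d ≤ 30.

Write $Z^{(p)}$ for the result of raising each coordinate to the p-th power. This operation respects matrix sums and products. Define
$$R=\mathbb F_q[\mathsf b,Z]\big/\big(Z_{c-1}^{(p)}-b_cZ_c:\ c\in\mathbb Z/5\big).$$
Give each Z-coordinate weight 1 and each $\mathsf b_l$ weight p−1. Let $R_{\le w}$ be the span of the monomials of weight at most w.

The relations rewrite the p-th power of each Z-coordinate, lowering the Z-degree without raising the weight. These leading powers are pairwise coprime. So the monomials with all Z-exponents below p form a basis of R.

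Evaluate an element of R at $g\in\tilde G$ by setting $b_c=1$ and $Z_c=g^{(p^c)}$. This identifies $R/(\mathsf b)$ with the ring of all functions on $\tilde G$. We record two consequences.

* Every function on $\tilde G$ has a representative of weight at most $w_0=5p\dim\mathfrak n$.
* An element of $R_{\le w}$ that vanishes on $\tilde G$ lies in $\sum_l\mathsf b_lR_{\le w}$.

Let Q be the least power of q that is at least $\max(w_0,w_1)$, where $w_1$ is specified below and depends only on p. Put
$$S_k(R)=R_{\le kQ}\cap\{r^Q:r\in R\}.$$
We define $S_k$ as the space of functions given by $S_k(R)$ for the choice $J_c=\{c,c+1\}$.

**Proof of (a).** The product rule is clear. For $i\in J_c$ and g ∈ G, define a homomorphism $R\to\mathbb F_q[s]$ by
$$Z_{c+j}\mapsto u_i(s^{p^j})\,g^{(p^{c+j})}\quad(0\le j\le4),\qquad b_c\mapsto u_i(s^q-s),$$
and $b_{c'}\mapsto1$ for c′ ≠ c. The relations are satisfied. Setting $s=a^{p^c}$ gives evaluation at $u_i(a)g$.

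An element of weight at most w maps to a polynomial of degree at most $wq/(p-1)\le2wp^4$. If $r^Q\in R_{\le kQ}$, the image of r therefore has degree at most $2kp^4$. Since r and $r^Q$ take the same values over $\mathbb F_q$, (a) follows.

**An operator that produces Q-th powers.** Here the $J_c$ are again arbitrary. Let $\beta_c$ be a second generic element of $U_{J_c}$, and list these new coordinates as $\zeta_1,\dots,\zeta_d$. Define a homomorphism $\tau:R\to R[[\zeta]]$ by
$$\tau(b_c)=b_c\beta_c,\qquad\tau(Z_c)=Z_c+Y_c,$$
where the $Y_c$ have no constant term and satisfy
$$Y_c=(\beta_c^{-1}-1)Z_c+\beta_c^{-1}b_c^{-1}Y_{c-1}^{(p)}.\tag{3}$$
Iteration gives a unique solution of (3), and (3) says exactly that τ respects the relations.

In a coordinate of $Y_c$, the coefficient of a ζ-monomial of degree j ≥ 1 has weight at most 4j−3. This is clear for the first term of (3). For the second term, use induction on j. The coordinates of $b_c^{-1}$ have weight at most 3(p−1), and
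$$p(4j-3)+3(p-1)=4pj-3.$$
It follows that for $\varphi\in R_{\le w}$, the coefficients of degree j in τ(φ) have weight at most w+4j.

Let $\mathcal K(\varphi)$ be the coefficient of $\prod_l\zeta_l^{Q-1}$ in τ(φ). Then
$$\mathcal K(R_{\le w})\subseteq R_{\le w+4dQ},\qquad\mathcal K(r^Q\varphi)=r^Q\mathcal K(\varphi).\tag{4}$$
The second identity holds because $\tau(r^Q)\equiv r^Q$ modulo $(\zeta_1^Q,\dots,\zeta_d^Q)$.

We use the following observation twice. Suppose $\Lambda_l$ is $\pm\zeta_l$ plus a linear combination of coordinates of smaller height. Then the coefficient of $\prod\zeta_l^{Q-1}$ in $\prod\Lambda_l^{Q-1}$ is 1. Indeed, a coordinate of greatest height occurs only in its own factor, so we can remove that factor and induct.

We claim that every value of $\mathcal K$ is a Q-th power. Iterating $Z_c=b_c^{-1}Z_{c-1}^{(p)}$ shows that R is spanned by elements $r^Q\prod\mathsf b_l^{\mu_l}$ with all $\mu_l<Q$. Each $\tau(\mathsf b_l)$ is affine in ζ, with linear part of the form just described. So $\mathcal K(\prod\mathsf b_l^{\mu_l})$ is 1 if all $\mu_l=Q-1$, and is 0 otherwise for reasons of degree. The claim now follows from (4).

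**Proof of (b).** If $\mathsf b_l$ is a coordinate of $b_c$, let $x_l$ be the same coordinate of $Z_c$ minus its constant value on H. Evaluate the coefficients of $\tau(x_l)$ at any g ∈ H. By (3), the resulting series has no constant term. Its linear part is $-\zeta_l$ plus a combination of coordinates of smaller height. By the observation,
$$\mathcal K\Big(\varphi\prod_lx_l^{Q-1}\Big)(g)=\varphi(g)\qquad(g\in H).\tag{5}$$
If φ has weight at most Q, the element on the left lies in $S_{5d+1}(R)\subseteq S_{151}(R)$. Since $Q\ge w_0$, this interpolates every function on H.

Let $T\in U_j$. Carry out the interpolation in the ring R′ defined by $J_c=\{c,c+1,j\}$. With $T_c=T^{(p^c)}$, the substitution
$$Z_c\mapsto T_c^{-1}Z_c,\qquad b_c\mapsto T_c^{-1}b_cT_c$$
is an automorphism of R′. It does not increase weights, and it acts on functions by $f\mapsto f(T^{-1}\cdot)$. Now map R′ to the ring for $J_c=\{c,c+1\}$ by setting the extra $\mathsf b$-coordinates to zero. This map preserves values and Q-th powers and does not increase weights. This proves (b).

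**Proof of (c).** Now $J_c=\{c,c+1\}$, so d = 15. Define R° in the same way as R, using only the coordinates of height at most 4. It does not depend on ℓ, and it maps naturally to R. The class H determines a maximal ideal $\mathfrak m$ of R°.

The equations $Z_c=b_c^{-1}Z_{c-1}^{(p)}$ show that the $\mathsf b_l$ span $\mathfrak m/\mathfrak m^2$. They also show that, modulo $\mathfrak m^2$, $x_l$ is $-\mathsf b_l$ plus a combination of $\mathsf b$-coordinates of smaller height. So the $x_l$ span $\mathfrak m/\mathfrak m^2$. By Nakayama's lemma, some $\varphi\in1+\mathfrak m$ satisfies $\varphi\mathfrak m\subseteq(x_1,\dots,x_{15})$.

Choose $\chi\in\mathfrak m$ with value 1 on every other class. If $u\in R_{\le w}$ vanishes on H, then u−χu vanishes on $\tilde G$. Hence $u=\chi u+\sum\mathsf b_lr_l$, with each $r_l$ of weight at most $w+O_p(1)$. Both φχ and the $\varphi\mathsf b_l$ are fixed R°-combinations of the $x_l$. Therefore
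$$\varphi u=\sum_lx_lt_l,\qquad t_l\in R_{\le w+w_1},$$
for a constant $w_1$ depending only on p. Take $w_1$ also to bound the weight of φ, for every class.

Put $\nu_H=\mathcal K(\varphi\prod x_l^{Q-1})$ and $x_{H,l}=x_l^Q$. By (5), $\nu_H=1$ on H. For $u\in S_k(R)$ vanishing on H, (4) gives
$$\nu_Hu=\mathcal K\Big(\varphi u\prod_lx_l^{Q-1}\Big)=\sum_lx_l^Q\,\mathcal K\Big(t_l\prod_{l'\ne l}x_{l'}^{Q-1}\Big).$$
The last factors lie in $S_{k+151}(R)$, as required.

**Running time.** We have $Q=O_p(\log N)$ and $|\tilde G|\le N^2$, and $R_{\le w}$ has dimension at most $|\tilde G|(w+1)^{30}$. Computing (5) uses only elements of weight O(Q) and power series in at most 30 variables truncated at degree O(Q). The elements φ in (c) are fixed finite data. So the stated computations take polynomial time. ∎

## 5. A gap independent of p

**Proposition 8.** There is an absolute constant $\delta_0>0$ with the following property for large p. Given a constraint system as in Lemma 3, one can compute in polynomial time a space W of dimension $O_p(1)$ and, for each patch P, a set $\mathcal C_P$ of W-valued codewords on P, such that:

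(a) If the system is satisfiable, some F: G → W has $F|_P\in\mathcal C_P$ for every P.

(b) Suppose some patches have labels $y_P\in\mathcal C_P$. If for a $1-\delta_0$ fraction of points g all five patches through g are labelled and their labels agree at g, then the system is satisfiable.

*Proof.* For each class H and each $T\in\mathcal U$, give F two scalar components $A_{H,T}$ and $A'_{H,T}$. Require
$$A'_{H,T}(Tg)=A_{H,T}(g)\qquad(g\in G).\tag{6}$$
The intended value of $A_{H,T}(g)$ for g ∈ H∩G is a(Tg).

Let $\Phi_{g,T}$ be a bivariate polynomial of degree at most 14 whose zero set in $\{0,\dots,7\}^2$ is $R_{g,T}$. We want to enforce
$$\prod_{\sigma=0}^7(A_{H,1}(g)-\sigma)=0,\qquad\Phi_{g,T}(A_{H,1}(g),A_{H,T}(g))=0\qquad(g\in H\cap G),\tag{7}$$
$$A'_{H,T}(g)-A_{TH,1}(g)=0\qquad(g\in TH\cap G).\tag{8}$$

Each of these $O_p(1)$ equations is imposed on a single class H′. It is a polynomial of degree at most 14 in the components, whose coefficients are known functions on H′∩G. Extend each coefficient by zero to H′, and then to a member of $S_{151}$ by Proposition 7(b). Call the resulting expression u. Add 15 new components $v_l$ to F, and require
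$$\nu_{H'}(g)u(g)=\sum_lx_{H',l}(g)v_l(g)\qquad\text{for every }g\in G.\tag{9}$$
This is the usual certification of zeros by division, as in [BS].

Let $\mathcal C_P$ consist of the codewords on P that satisfy all instances of (6) and (9) supported in P.

**Proof of (a).** Given a solution a, choose $A_{H,T}$ and $A'_{H,T}$ in $S_{151}$ by Proposition 7(b). Each u lies in $S_{15\cdot151}$ and vanishes on its class. Proposition 7(c) supplies $v_l\in S_{16\cdot151}$. Since $2\cdot16\cdot151\le5000$, all components are codewords of degree D.

**Proof of (b).** Take $\delta_0$ from Corollary 6 with γ = 1/2. We obtain a codeword F on G that satisfies every instance of (6) and (9) at half of the points g or more.

The difference of the two sides of (9) is a codeword of degree 16D. By Lemma 1(c), it vanishes identically.

Now consider the difference of the two sides of (6), with $T\in U_j$, on a line of type i. If i and j are equal or nonadjacent, T commutes with $U_i$, so the difference has degree at most D in either twist of that line. If they are adjacent, Lemma 4 shows that $A'_{H,T}$ has total degree at most 5D on the {i,j}-residue, in the shared twist. The coordinates of $Tu_i(a)$ are affine in a, so the difference has degree at most 5D in that twist. By Lemma 1(c), it also vanishes identically.

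So (6) and (9) hold everywhere. Restricting (9) to its class gives (7) and (8). Define $a(g)=A_{H,1}(g)$ for g ∈ H∩G. Then (6) and (8) give $A_{H,T}(g)=a(Tg)$, and (7) says that a is a solution. ∎

## 6. Powering with arbitrarily small error

In this section, the $\mathcal C_P$ are arbitrary sets of W-valued codewords on the patches. We call their elements *labels*. Let f: G → W be any function.

Consider the following stationary walk. Choose a uniform patch $P_0$. Given $P_j$, choose a uniform point $g_j\in P_j$, and then a uniform patch $P_{j+1}$ through $g_j$.

A *local solution of radius r* at P is a function Y on the union of the patches reachable from P in at most r steps, whose restriction to each such patch is a label.

For $y\in\mathcal C_P$, define
$$a_0(P,y)=\Pr_{g\in P}[y(g)=f(g)],$$
$$a_{j+1}(P,y)=\mathbb E_{g\in P}\,\mathbb E_{P'\ni g}\max\{a_j(P',y'):y'\in\mathcal C_{P'},\ y'(g)=y(g)\}.$$
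An empty maximum is zero. By induction, every local solution Y of radius r at P satisfies
$$\Pr[Y(g_r)=f(g_r)\mid P_0=P]\le a_r(P,Y|_P).\tag{10}$$
Put $\alpha=\mathbb E_P\max_ya_r(P,y)$.

**Proposition 9.** For all ε, δ > 0 there are r and $p_0$ such that the following holds for $p\ge p_0$. If α ≥ ε, there are j ≤ r and labels $y_P$ on some of the patches with the following property. For a 1−δ fraction of points g, all five patches through g are labelled, their labels agree at g, and each has $a_j(P,y_P)\ge\alpha-\varepsilon/2$.

*Proof.* Put m = ⌈8/ε⌉. Let $A_j(P)\in[0,1]^m$ list the m largest values of $a_j(P,\cdot)$ in decreasing order, padded with zeros if necessary. Break all ties by a fixed order.

**Step 1: few labels have large value.** Choose a uniform patch P, a uniform g ∈ P and a uniform P′ ∋ g. Let $y_1,\dots,y_m$ be the best labels for $a_{j+1}(P,\cdot)$, in order. Let $y'_i$ attain the maximum in the definition of $a_{j+1}(P,y_i)$, and put $V_i=a_j(P',y'_i)$. If either label is missing, put $V_i=0$. Then
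$$\mathbb E[V\mid P]=A_{j+1}(P).\tag{11}$$

Given P, the values $y_i(g)$ are distinct except with probability at most $m^2\eta$. When they are distinct, so are the $y'_i$. In that case the decreasing rearrangement V* of V satisfies
$$V^*\le A_j(P')\quad\text{in every coordinate.}\tag{12}$$

Distinctness also gives $\|A_0(P)\|_1\le1+m^3\eta$. By (11), (12) and induction,
$$\|A_j(P)\|_1\le1+(j+1)m^3\eta\le2\qquad(j\le r),\tag{13}$$
once p is large in terms of r and m. Also, $V_1$ never exceeds the first coordinate of $A_j(P')$. So the mean of that coordinate is nonincreasing in j, and it is at least α for j ≤ r.

**Step 2: at some time the values stabilize.** Let $\Psi_j=\mathbb E_P\|A_j(P)\|_2^2$, which lies in [0,2]. Choose j < r with $\Psi_j-\Psi_{j+1}\le2/r$. By (11),
$$\mathbb E\|V-A_{j+1}(P)\|^2=\mathbb E\|V\|^2-\Psi_{j+1}.$$
When (12) holds, $\|A_j(P')-V^*\|^2\le\|A_j(P')\|^2-\|V\|^2$. Allowing for its failure, we get
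$$\mathbb E\|A_j(P')-V^*\|^2\le\Psi_j-\mathbb E\|V\|^2+2m^3\eta.$$
The two left sides therefore sum to at most
$$\xi:=2/r+2m^3\eta.$$
Sorting does not increase Euclidean distance, so $\mathbb E\|A_j(P')-A_{j+1}(P)\|^2\le2\xi$.

Given g, the patches P and P′ are independent and uniform among the five through g. Condition on their types. When the types differ, Lemma 1(b) gives, for real functions φ(P) and ψ(P′),
$$\mathbb E(\varphi-\psi)^2\ge(\mathbb E\varphi-\mathbb E\psi)^2+(1-\lambda)(\operatorname{Var}\varphi+\operatorname{Var}\psi).$$
Apply this to each coordinate and each pair of distinct types. With $\bar A=\mathbb E_PA_j(P)$, we obtain
$$\mathbb E\|A_j(P')-\bar A\|^2+\mathbb E\|V-\bar A\|^2=O(\xi).\tag{14}$$

**Step 3: matching lists.** We have $\bar A_1\ge\alpha\ge\varepsilon$, and $\bar A_m\le2/m\le\varepsilon/4$ by (13). Put θ = ε/(4m). There is a least L < m with $\bar A_L-\bar A_{L+1}>\theta$, and it satisfies $\bar A_L\ge\alpha-\varepsilon/4$. Let $\mathcal L(P)$ be the list of the L best labels for $a_j(P,\cdot)$, padded with dummy entries if necessary.

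Call a point g *good* if it satisfies both of these conditions:

1. For all 25 pairs P, P′ through g, the values $y_i(g)$ are distinct, and both V and $A_j(P')$ are within θ/3 of $\bar A$ in every coordinate.
2. Whenever labels in the lists of two different patches through g agree at g, they agree on the whole intersection of those patches.

Use (14) and Markov's inequality for the first condition. For the second, the intersection is a residue, on which distinct codewords agree at most an η fraction of the time. So the fraction of bad points is at most
$$\xi'=O(\xi/\theta^2).$$

Let g be good and let P, P′ contain g. For i ≤ L, we have $V_i\ge\bar A_L-\theta/3$, which exceeds the (L+1)-st coordinate of $A_j(P')$. Hence the distinct labels $y'_1,\dots,y'_L$ make up exactly $\mathcal L(P')$. Fixing P and varying P′ shows that all five lists take the same set of L distinct values at g. Every label in these lists has $a_j\ge\alpha-\varepsilon/2$.

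**Step 4: choosing one label from each list.** Number each list by 1,…,L. If an edge {P,P′} of X has a good point in P∩P′, match the two lists by their values at that point. By condition 2, the matching does not depend on the choice of good point. Put the identity on all other edges.

This cochain violates no triangle in the top face of a good point. So it violates at most a ξ′ fraction of triangles. Take p > m. By Lemma 2, we can renumber the lists so that all but an O(ξ′) fraction of edges carry the identity.

Let $y_P$ be the first entry of each renumbered list, leaving P unlabelled if that entry is a dummy. The conclusion holds at every good point whose ten edges carry the identity. These form a 1−O(ξ′) fraction of all points. Choose r large in terms of ε and δ, and then choose p large. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** Choose r and p by Proposition 9, with $\delta=\delta_0$. Apply Lemma 3 and Proposition 8 to the circuit, and build the following instance.

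* The left vertices are the patches. Their labels are the local solutions of radius r.
* The right vertices are the points of G. Their labels are the elements of W.
* Each walk $P_0,g_0,\dots,P_r,g_r$ gives an edge from $P_0$ to $g_r$. Its map is evaluation at $g_r$.

If some patch has no local solution, the circuit is unsatisfiable, and we output a fixed instance of value at most ε. Otherwise, we repeat labels as needed to obtain a common left alphabet.

The degrees and alphabets depend only on ε. The size is $O_\varepsilon(N)=O_\varepsilon(n\log n)$, and the construction takes polynomial time.

If the circuit is satisfiable, the function F of Proposition 8(a) and its restrictions satisfy every edge. Conversely, suppose a labelling has value at least ε, and let f be its right side. By (10), α ≥ ε. Proposition 9 then supplies the labels required by Proposition 8(b), so the circuit is satisfiable. ∎

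**Proof of Theorem B.** Let C be the space of scalar codewords on G, and let $\mathcal C_P$ be the space of all scalar codewords on P. The relative distance of C is at least 1−η. By Proposition 7(b), its rate is at least $q^{-20}$. The view of a patch is the multiset of endpoints $g_r$ of the walks starting there.

The first inequality of the theorem holds because $g_r$ is uniform. By (10), the middle term is at most α. It remains to show that agr(f, C) ≥ α−ε, and we may assume α ≥ ε.

Apply Proposition 9 with a sufficiently small δ, and then Corollary 6. We obtain F ∈ C and j ≤ r such that
$$\mu_j:=\mathbb E_Pa_j(P,F|_P)\ge\alpha-3\varepsilon/4.$$
Note that $\mu_0$ is the agreement of f with F.

The proof of (13) applies to any list length, so we may use it with $m'=\lfloor\eta^{-1/4}\rfloor$ when p is large. For i ≤ r, every label outside the best m′ for $a_i(P,\cdot)$ then has value at most 2/m′. The probability that one of those m′ labels, other than $F|_P$, agrees with F at a uniform point of P is at most m′η. The recursion for $a_{i+1}$ therefore gives
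$$\mu_{i+1}\le\mu_i+2/m'+m'\eta.$$
For large p, we have r(2/m′+m′η) ≤ ε/4. Hence $\mu_0\ge\alpha-\varepsilon$. ∎
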